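\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{intropropn}[introthm]{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{observation}[thm]{Observation}
\newtheorem{warning}[thm]{Warning}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spc}{\mathrm{Spc}}
\newcommand{\Latt}{\mathrm{Latt}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\CAlg}{\mathrm{CAlg}}
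\newcommand{\coCAlg}{\mathrm{coCAlg}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator*{\colim}{colim}

\title{Adams operations on the algebraic K-theory\\ of commutative ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct $p$-adic Adams operations on the algebraic K-theory of connective commutative ring spectra: for every prime $p$, the group $\Z_p^\times$ acts naturally and coherently on the $\mathbb E_\infty$-ring $K(R)^\wedge_p$. The action extends Quillen's operations, is continuous on homotopy groups, and commutes with the cyclotomic trace. This proves conjectures of Blumberg and Mandell for all connective $\mathbb E_\infty$-rings, including the sphere spectrum.

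The main step is a rigidity theorem for the trace of strict units. We prove it by rewriting natural multiplicative maps as maps of product-preserving functors on a Lawvere theory, where they turn out to form a discrete space. Left Kan extension, a universal property of K-theory due to Annala--Iwasa, and the Dundas--Goodwillie--McCarthy theorem then carry the resulting symmetry to all connective rings. For nonconnective rings we obtain individual operations from the multiplicative norms on equivariant K-theory.
\end{abstract}

\tableofcontents

\section{Introduction}
Much of what is known about the algebraic K-theory of a commutative ring is organized by the \emph{Adams operations} $\psi^k$. On $K_0$ they are the natural additive operations satisfying
\begin{equation}\label{eq:line}
  \psi^k[L]=[L]^k
\end{equation}
for line bundles $L$, and Quillen extended them to the higher K-groups, see \cite{Hiller,Kratzer}. Their rational eigenspaces are the motivic cohomology groups.

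The construction rests on exterior powers, or equivalently on algebraic representations of the general linear groups. Neither is available over the sphere spectrum $\Sph$, so the construction does not apply to Waldhausen's $A(*)=K(\Sph)$, or to $K(ku)$ and $K(MU)$. Topological Hochschild homology behaves better. For any $\mathbb E_\infty$-ring $R$ we have \cite{MSV}
\begin{equation}\label{eq:THH}
  \THH(R)\simeq R^{\otimes S^1},
\end{equation}
and the self-maps of the circle induce operations on the right-hand side. The purpose of this paper is to show that \eqref{eq:line} and \eqref{eq:THH} are compatible to all orders of coherence, and to glue them together.

\subsection*{Adams operations for ring spectra}
Fix a prime $p$, put $\Gamma=\Z_p^\times$, and write $K_p$, $\TC_p$ and $\THH_p$ for the $p$-completed theories.

In their calculation of $\pi_*K(\Sph)$, Blumberg and Mandell \cite{BM} found that for odd $p$ the spectrum $K_p(\Sph)$ splits into $p-1$ summands, as if it carried Adams operations. They conjectured that for $\mathbb E_\infty$-rings $R$ the group $\Gamma$ acts naturally, in the homotopy category, on $K_p(R)$ and $\TC_p(R)$. For connective $R$ these actions should extend Quillen's operations, be continuous on homotopy groups, and commute with the cyclotomic trace. We prove this for all connective $R$, in a multiplicative and homotopy coherent form:

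\begin{introthm}[See Theorems~\ref{thm:action}, \ref{thm:quillen} and~\ref{thm:continuity}]\label{introthm:main}
  There are $\Gamma$-actions $a\mapsto\psi^a$ on the functors $K_p$ and $\TC_p$ from connective $\mathbb E_\infty$-rings to $p$-complete $\mathbb E_\infty$-rings, with the following properties.
  \begin{enumerate}
    \item The natural $\mathbb E_\infty$-maps
    \[ K_p(R)\xrightarrow{\ \mathrm{tr}\ }\TC_p(R)\longrightarrow\THH_p(R) \]
    refine to $\Gamma$-equivariant maps. Here an integer $k$ prime to $p$ acts on $\THH_p(R)$ through the self-map of $S^1$ of degree $k$.
    \item For a commutative ring $A$ and an integer $k$ prime to $p$, the map $\Omega^\infty K(A)\to\Omega^\infty K_p(A)$ intertwines Quillen's $k$-th Adams operation with $\psi^k$, up to a homotopy that is natural in $A$.
    \item For every element $x$ of $\pi_nK_p(R)$ or $\pi_n\TC_p(R)$, the function $a\mapsto\psi^a(x)$ is continuous for the $p$-adic topologies.
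  \end{enumerate}
\end{introthm}

The prime $2$ is included, and there are no finiteness hypotheses on $R$. Since $\Gamma$ acts by ring maps, it also acts on the cofiber of the unit of $K_p(\Sph)$, which is the $p$-completed smooth Whitehead spectrum of a point. The idempotents of the group ring $\Z_p[\mu_{p-1}]$ give an Adams splitting in general:

\begin{introcor}
  For every connective $\mathbb E_\infty$-ring $R$ there is a natural decomposition
  \[ K_p(R)\simeq\bigoplus_{i\in\Z/(p-1)}K_p(R)^{(i)}, \]
  where $\omega\in\mu_{p-1}\subseteq\Gamma$ acts on the $i$-th summand as $\omega^i$. It defines a grading of the ring $\pi_*K_p(R)$, and the trace maps it to the corresponding decomposition of $\TC_p(R)$.
\end{introcor}

\subsection*{Rigidity of strict units}
The spectrum $K_p(R)$ is the pullback of $K_p(\pi_0R)$ and $\TC_p(R)$ over $\TC_p(\pi_0R)$. To act on a pullback, it is not enough to know that the two maps commute with the operations on homotopy groups. We need all the higher coherences, for the group action and for the multiplication simultaneously.

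We obtain them by a method resembling that of Cnossen, Haugseng, Lenz and Linskens \cite{CHLL}. These authors encode a coherent multiplicative structure as a product-preserving functor on a small explicit category, in their case a category of spans or bispans. To compare two such structures, they show that there is no choice to be made on a small category of generators, and then transport the comparison along a left Kan extension and a symmetric monoidal localization. Our argument has similar steps. Our small category is the Lawvere theory $\Latt$ of finitely generated free abelian groups, and the absence of choices is the following statement:

\begin{introthm}[See Theorem~\ref{thm:rigid}]\label{introthm:rigid}
  The space of $\mathbb E_\infty$-maps
  \[ \Sigma^\infty_+BM\longrightarrow\TC_p(\Sph[M]), \]
  natural in $M\in\Latt$, is discrete and embeds into $\Z_p$. Every such natural map admits a unique $\Gamma$-equivariant refinement after $p$-completing its source.
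\end{introthm}

\subsection*{Norms and nonconnective rings}
The pullback square is not available for nonconnective $R$, and we do \emph{not} construct a $\Gamma$-action on $K_p(R)$ in that case. Theorem~\ref{introthm:main} does give an action on $L_{T(n)}K(R)$ for $n\geq2$, because this spectrum only depends on the connective cover of $R$ \cite{LMMT}. Before localization, the normed structure on equivariant K-theory from \cite{CHLL} provides individual operations:

\begin{intropropn}[See Proposition~\ref{propn:norm}]
  Let $\ell\neq p$ be a prime with $\ell\not\equiv1\bmod p$. For arbitrary $\mathbb E_\infty$-rings $R$ in which $\ell$ is invertible, there is a natural self-map of the spectrum $K_p(R)$ that induces Quillen's $\ell$-th Adams operation when $R$ is discrete.
\end{intropropn}

\subsection*{Related work}
Adams operations on $\THH$ go back to McClure--Schw\"anzl--Vogt \cite{MSV}, and operations on $\TC$ were constructed in \cite{ABGHLM}. The idea of letting $\Gamma$ act through the $p$-completed circle is due to Bhatt--Morrow--Scholze \cite[\S9.4]{BMS}. Section~\ref{sec:circle} only spells out their construction with the coherences that we need.

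For discrete rings, Kantorovitz \cite{Kantorovitz} proved that the Dennis trace commutes with Adams operations rationally, and Corti\~nas--Haesemeyer--Weibel \cite{CHW} treated negative cyclic homology in characteristic zero. Stable Adams operations on the K-theory of schemes were constructed by Riou \cite{Riou} and, as $\mathbb E_\infty$-maps, by Bachmann--Hopkins \cite{BH} using a motivic Snaith theorem. Elmanto--Morrow \cite{EM} use the work of Annala--Iwasa \cite{AI} to construct such operations in their study of K-theory and the trace in equal characteristic. Our use of \cite{AI} follows these precedents. What we add is the coherent $\Gamma$-equivariance of the cyclotomic trace over $\Z$, which is what permits the passage to ring spectra.

The calculation in Lemma~\ref{lemma:points} is of the kind that underlies the cochain models of Mandell \cite{Mandell} and Yuan \cite{Yuan}. Spherical cochains on the circle are analyzed in a similar way in \cite{BHLS}. The cancellation used in Proposition~\ref{propn:TCsmooth} is modelled on \cite[\S2]{CMM}. Extracting Adams operations from cyclic tensor powers is an idea of Atiyah \cite{Atiyah}; see \cite{BMTW} for a version for $K_0$ of complexes.

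\subsection*{Outline}
Section~\ref{sec:circle} constructs the action on $\TC_p$, and Section~\ref{sec:rigid} proves Theorem~\ref{introthm:rigid}. In Section~\ref{sec:K} we build the action on $K_p$ and compare it with Quillen's operations. Continuity is established in Section~\ref{sec:cont}, and Section~\ref{sec:norm} treats nonconnective rings. An appendix records the closure properties of smooth $\Gamma$-modules.

\subsection*{Notations and conventions}
\begin{itemize}
  \item We regard $\Gamma$ as a discrete group. An \emph{action} on an object of an $\infty$-category is a functor out of $B\Gamma$.
  \item $\Spc$ is the $\infty$-category of spaces, and $\Sp_p$ is that of $p$-complete spectra with the completed tensor product and unit $\Sph_p$. We put $\Sph_p[X]=(\Sigma^\infty_+X)^\wedge_p$.
  \item $R^{\otimes X}$ is the colimit in $\mathbb E_\infty$-rings of the constant diagram $R$ on a space $X$. The circle group is denoted $\T$.
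  \item $\Fun^\times$ and $\Fun^\amalg$ denote functors preserving finite products and finite coproducts. For functors $F,G$ with values in $\CAlg(\Sp_p)$, we write $\Nat(F,G)$ for their mapping space.
  \item $K$ is connective K-theory. We use the lax symmetric monoidal cyclotomic trace of \cite{BGT} and the description of $\TC$ in \cite{NS}.
\end{itemize}

\section{Norms indexed by the $p$-adic circle}\label{sec:circle}
The cyclotomic structure on $\THH(R)$ is built from the indexed tensor powers $R^{\otimes X}$ and the Tate diagonal. In this section we replace the circle by $B\Z_p$ in this description, which makes the action of $\Gamma$ visible.

\subsection{Some $p$-adic equivalences}
\begin{lemma}\label{lemma:padic}\
  \begin{enumerate}
    \item For every abelian group $M$, the map $BM\to B(M\otimes\Z_p)$ is an $\F_p$-homology equivalence. So is $i\colon B\T=B^2\Z\to B^2\Z_p$.
    \item For every connective $\mathbb E_\infty$-ring $R$, the map $\THH(R)\to R^{\otimes B\Z_p}$ is a $p$-adic equivalence.
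    \item For every local system of spectra $Y$ on $B^2\Z_p$, the map $\lim Y\to(i^*Y)^{h\T}$ is a $p$-adic equivalence.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The group $\Z_p/\Z$ is uniquely $p$-divisible. Hence so are the kernel $\mathrm{Tor}(M,\Z_p/\Z)$ and the cokernel $M\otimes\Z_p/\Z$ of $M\to M\otimes\Z_p$. Such groups are $\F_p$-acyclic, so (1) follows from the Serre spectral sequence.

  Both sides of (2) preserve sifted colimits in $R$. For a free algebra $R=\Sym(V)$ the map is $\Sym(V\otimes S^1_+)\to\Sym(V\otimes B\Z_{p+})$, which is a $p$-adic equivalence by (1).

  For (3) we may replace $Y$ by $Y/p$. Both sides commute with the limit of the Postnikov tower and preserve $n$-truncated objects for every $n$. This reduces us to a local system concentrated in one degree. It is then constant at a $\Z/p^2$-module, and (1) applies.
\end{proof}

\subsection{The action on topological cyclic homology}
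\begin{construction}\label{constr:TC}
  Let $\cB=(B^2\Z_p)_{h\Gamma}$, with projection $r\colon\cB\to B\Gamma$ and base point section $s\colon B\Gamma\to\cB$. Multiplication by $p$ induces a map $q\colon\cB\to\cB$ over and under $B\Gamma$, with fibers $BC_p$, where $C_p=\Z_p/p$. Let $q_\dagger$ be the fiberwise Tate construction along $q$. It is a lax symmetric monoidal endofunctor of $\Fun(\cB,\Sp)$, and it receives a lax symmetric monoidal transformation from the right Kan extension $q_*$ \cite[I.3.1 and I.3.9]{NS}.

  For a connective $\mathbb E_\infty$-ring $R$, regarded as a constant diagram on $B\Gamma$, put
  \[ X_R=s_!R\in\Fun(\cB,\CAlg(\Sp)). \]
  Thus $s^*X_R=R^{\otimes B\Z_p}$, with $\Gamma$ acting through $B\Z_p$.

  To define a Frobenius, form the pullback
  \[
    \begin{tikzcd}
      (BC_p)_{h\Gamma}\ar[r,"j"]\ar[d,"q'"'] & \cB\ar[d,"q"]\\
      B\Gamma\ar[r,"s"'] & \cB.
    \end{tikzcd}
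  \]
  The equivalence $qs\simeq s$ gives a section $\sigma$ of $q'$ with $j\sigma\simeq s$. The unit $R\to s^*X_R$ is therefore adjoint to a map $\sigma_!R\to j^*X_R$, whose source is $R^{\otimes C_p}$ on each fiber of $q'$. We obtain $\Gamma$-equivariant $\mathbb E_\infty$-maps
  \[ R\xrightarrow{\ \Delta\ }(R^{\otimes C_p})^{tC_p}\longrightarrow q'_\dagger j^*X_R\simeq s^*q_\dagger X_R. \]
  Here the Tate diagonal $\Delta$ is equivariant in a unique way, because the space of lax symmetric monoidal transformations $\mathrm{id}_\Sp\to((-)^{\otimes C_p})^{tC_p}$ is contractible \cite[III.3.1]{NS}. The composite is adjoint to a map
  \[ \varphi\colon X_R\longrightarrow q_\dagger X_R. \]
  We now have two maps $r_*X_R\to r_*q_\dagger X_R$ of $\mathbb E_\infty$-rings with $\Gamma$-action. One is induced by $\varphi$. The other is $\can\colon r_*X_R\simeq r_*q_*X_R\to r_*q_\dagger X_R$. Let $\TC'(R)$ be the $p$-completion of their equalizer.
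\end{construction}

\begin{propn}\label{propn:TC}
  After forgetting the actions, the map $\TC'(R)\to(s^*X_R)^\wedge_p$ is naturally equivalent to the $\mathbb E_\infty$-map $\TC_p(R)\to\THH_p(R)$.
\end{propn}
\begin{proof}
  By \cite[1.5]{NS}, $\TC_p(R)$ is the $p$-completed equalizer of
  \begin{equation}\label{eq:NS}
    \can,\varphi\colon\THH(R)^{h\T}\rightrightarrows\big(\THH(R)^{tC_p}\big)^{h\T}.
  \end{equation}
  By \cite[IV.2.3]{NS}, the Frobenius here is the $\T$-equivariant $\mathbb E_\infty$-map adjoint to $R\to(R^{\otimes C_p})^{tC_p}\to\THH(R)^{tC_p}$.

  The pullback of $q$ along $i\colon B\T\to\cB$ is $B\T\to B(\T/C_p)\simeq B\T$. Thus $i^*q_\dagger X_R\simeq(i^*X_R)^{tC_p}$, and by construction the map $\THH(R)\to i^*X_R$ commutes with the Frobenii. We get maps from both $\TC_p(R)$ and $\TC'(R)$ to the $p$-completed equalizer of $(i^*X_R)^{h\T}\rightrightarrows((i^*X_R)^{tC_p})^{h\T}$. They are equivalences by parts (2) and (3) of Lemma~\ref{lemma:padic}, respectively, and they are compatible with the maps to $(s^*X_R)^\wedge_p\simeq\THH_p(R)$.
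\end{proof}

From now on $\TC_p$ and $\THH_p$ carry the actions provided by this proposition. An integer $k$ acts on $\THH_p$ as stated in Theorem~\ref{introthm:main}, since $B\Z\to B\Z_p$ commutes with multiplication by $k$.

\section{Rigidity of strict units}\label{sec:rigid}
We consider three functors $\Latt\to\CAlg(\Sp_p)$ with $\Gamma$-action:
\[ E(M)=\Sph_p[B(M\otimes\Z_p)],\quad T(M)=\TC_p(\Sph[M]),\quad H(M)=\THH_p(\Sph[M]). \]
The action on $E$ is by multiplication on $\Z_p$. Note that $E(M)\simeq\Sph_p[BM]$ by Lemma~\ref{lemma:padic}. The goal of this section is to show:

\begin{thm}\label{thm:rigid}
  The space $\Nat(E,T)$ is discrete, it embeds into $\Z_p$, and $\Gamma$ acts trivially on it. In particular $\Nat(E,T)^{h\Gamma}\to\Nat(E,T)$ is an equivalence.
\end{thm}

The proof is given in \S\ref{subsec:maps}, after some preparations.

\subsection{The Lawvere theory of lattices}
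\begin{observation}\label{obs:lawvere}
  The direct sum in $\Latt$ is both a coproduct and a product. For a symmetric monoidal $\infty$-category $\cV$, we may therefore apply \cite[2.4.3.18 and 3.2.4.7]{HA} to both $\cV$ and $\cV^\op$. This gives equivalences
  \[ \Fun^\amalg(\Latt,\CAlg(\cV))\simeq\Fun^\otimes(\Latt,\cV)\simeq\Fun^\times(\Latt,\coCAlg(\cV)), \]
  natural in $\cV$. So for such functors a natural map of algebras is the same as a natural map of coalgebras. For $\cV=\Spc$, the right-hand side is $\Fun^\times(\Latt,\Spc)$. This is the $\infty$-category of connective $\Z$-modules, where $N$ corresponds to $M\mapsto\Omega^\infty(M\otimes_\Z N)$.
\end{observation}

Colimits of coalgebras are computed on underlying objects. Hence the functor $\Sph_p[-]\colon\Spc\to\coCAlg(\Sp_p)$ has the right adjoint
\[ W=\Map_{\coCAlg(\Sp_p)}(\Sph_p,-). \]
Both adjoints preserve finite products.

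\begin{lemma}\label{lemma:loop}
  Let $Y\in\Fun^\times(\Latt,\Spc)$, and let $B$ denote the functor $M\mapsto BM$. Then the map $\Map(B,Y)\to\Nat(\Sph_p[B],\Sph_p[Y])$ is equivalent to the map
  \[ \Omega Y(\Z)\longrightarrow\Omega W(\Sph_p[Y(\Z)]) \]
  induced by the unit of the adjunction.
\end{lemma}
\begin{proof}
  By Observation~\ref{obs:lawvere} and adjunction, $\Nat(\Sph_p[B],\Sph_p[Y])$ is the space of maps $B\to W(\Sph_p[Y])$ in $\Fun^\times(\Latt,\Spc)$. The functor $B$ corresponds to the module $\Sigma\Z$, so it corepresents $Y'\mapsto\Omega Y'(\Z)$.
\end{proof}

\begin{lemma}\label{lemma:points}
  The map $\Z_p=\Omega(\Z\times B\Z_p)\to\Omega W(\Sph_p[\Z\times B\Z_p])$ is an equivalence.
\end{lemma}
\begin{proof}
  We first discard the other components. For coalgebras $C$ and $C'$, the map $W(C)\to W(C\oplus C')$ is an inclusion of components. To see this, choose a small stable symmetric monoidal full subcategory $\mathcal D\subseteq\Sp_p^\op$ containing $C$ and $C'$. In $\CAlg(\mathrm{Ind}\,\mathcal D)$ the inclusion of $C$ becomes the projection from a product onto a factor. This inverts an idempotent, so it is an epimorphism.

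  It thus suffices to treat $\Sph_p[B\Z_p]\simeq\Sph_p[S^1]$. This coalgebra is dualizable, so
  \[ \Omega W(\Sph_p[S^1])\simeq\Omega\Map_{\CAlg}(\Sph^{S^1},\Sph_p)\simeq\Map_{\CAlg}(D,\Sph_p),\qquad D=\big(\Sph\otimes_{\Sph^{S^1}}\Sph\big)^\wedge_p. \]
  The skeletal filtration of the bar construction has graded pieces $\Sigma^n(\Sigma^{-1}\Sph)^{\otimes n}\simeq\Sph$, so $D$ is connective. We have $\F_p^{S^1}\simeq\colim_m\F_p^{B\Z/p^m}$, and the Eilenberg--Moore theorem for finite $p$-groups \cite{Dwyer} gives
  \[ \F_p\otimes D\simeq\colim_m\;\F_p\otimes_{\F_p^{B\Z/p^m}}\F_p\simeq\colim_m\F_p^{\Z/p^m}. \]
  In particular the last ring is $\pi_0(D)/p$. Its idempotents lift uniquely to $\pi_0D$, since $D$ is $p$-complete. As each $\Sph^{\Z/p^m}$ is \'etale over $\Sph$, we obtain an $\mathbb E_\infty$-map $\colim_m\Sph^{\Z/p^m}\to D$. It is an $\F_p$-homology equivalence of connective spectra, hence a $p$-adic equivalence. Therefore
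  \[ \Map_{\CAlg}(D,\Sph_p)\simeq\lim_m\Map_{\CAlg}(\Sph^{\Z/p^m},\Sph_p)\simeq\lim_m\Z/p^m=\Z_p, \]
  and a point of this space is detected by the induced map $\F_p\otimes D\to\F_p$. For the point given by a loop $c\in\Z_p$, the restriction of this map to $\F_p^{\Z/p^m}$ is evaluation at $c\bmod p^m$, by naturality along $B\Z_p\to B\Z/p^m$. So the map in the statement is identified with the identity of $\Z_p$.
\end{proof}

\subsection{Maps into $\THH$ and $\TC$}\label{subsec:maps}
\begin{propn}\label{propn:THH}
  The space $\Nat(E,H)$ is equivalent to the set $\Z_p$, and $\Gamma$ acts trivially on it.
\end{propn}
\begin{proof}
  The functor $\Sigma^\infty_+\Omega^\infty$ from connective spectra to $\mathbb E_\infty$-rings preserves colimits, so $H(M)\simeq\Sph_p[\Omega^\infty(M\otimes\Sigma^\infty_+B\Z_p)]$. The base point of $B\Z_p$ is fixed by $\Gamma$. Hence $1$-truncation gives a natural equivariant map
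  \[ H(M)\longrightarrow\Sph_p[M\times B(M\otimes\Z_p)]. \]
  It is an equivalence, because by Lemma~\ref{lemma:padic} both sides receive compatible equivalences from $\Sph_p[M\times BM]$.

  Lemmas~\ref{lemma:loop} and~\ref{lemma:points} now show that $\Nat(E,H)\simeq\Z_p$. The element $c$ corresponds to the transformation induced by
  \[ (0,c)\colon B(M\otimes\Z_p)\longrightarrow M\times B(M\otimes\Z_p). \]
  Multiplication by $c$ commutes with $\Gamma$, so every element is fixed.
\end{proof}

The next lemma is a well-known consequence of the Segal conjecture.

\begin{lemma}\label{lemma:segal}
  For $M\in\Latt$ the Frobenius $H(M)\to\THH(\Sph[M])^{tC_p}$ is an equivalence.
\end{lemma}
\begin{proof}
  Let $X=M\otimes\mathbb R/\Z$. By \cite[\S IV.3]{NS}, $\THH(\Sph[M])\simeq\Sigma^\infty_+LX$, and the Frobenius is induced by the map $LX\to(LX)^{C_p}$ that traverses a loop $p$ times. We may replace the free loop space by its subspace $M\times X$ of affine loops. A generator of $C_p$ acts on $\{m\}\times X$ as translation by $m/p$. The map above is thus a homeomorphism onto the fixed set $pM\times X$. The remaining components form a finite-dimensional free $C_p$-complex, which does not contribute to the Tate construction.

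  It remains to see that $Y\to Y^{tC_p}$ is a $p$-completion for $Y=\Sigma^\infty_+(M\times X)$ with trivial action. Since $X$ is a finite complex, we may take $Y=\Sigma^\infty_+M$. The complement of the diagonal in $M^p$ is a free $C_p$-set, so this map is equivalent to the Tate diagonal $Y\to(Y^{\otimes C_p})^{tC_p}$. The latter is a $p$-completion for every bounded below spectrum \cite[III.1.7]{NS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
  Put $H'(M)=\THH(\Sph[M])^{tC_p}$. By \eqref{eq:NS}, $\Nat(E,T)$ is the equalizer of two maps
  \[ \Nat(E,H)^{h\T}\rightrightarrows\Nat(E,H')^{h\T}. \]
  The spaces $\Nat(E,H)$ and $\Nat(E,H')$ are discrete by Proposition~\ref{propn:THH} and Lemma~\ref{lemma:segal}. As $\T$ is connected, they agree with their homotopy fixed points. Hence $\Nat(E,T)\to\Nat(E,H)$ is an injection of discrete spaces. It is $\Gamma$-equivariant because $\TC_p\to\THH_p$ is, so the theorem follows from Proposition~\ref{propn:THH}.
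\end{proof}

\section{The action on algebraic K-theory}\label{sec:K}
We now transport the equivariance of Theorem~\ref{thm:rigid} from lattices to smooth $\Z$-algebras, then to all commutative rings, and finally to connective ring spectra.

\subsection{From lattices to units}
Let $\Sm$ be the category of smooth $\Z$-algebras, and define $P\colon\Sm\to\CAlg(\Sp_p)$ by
\[ P(A)=\Sph_p[B(A^\times\otimes\Z_p)]\simeq\Sph_p[BA^\times]. \]
The first description gives $P$ a $\Gamma$-action. For every $\mathbb E_\infty$-ring $R$, the inclusion of the free modules of rank one induces a natural $\mathbb E_\infty$-map $\Sigma^\infty_+B\mathrm{GL}_1(R)\to K(R)$. In particular we have a map $v\colon P\to K_p$.

\begin{propn}\label{propn:units}
  The map $\mathrm{tr}\circ v\colon P\to\TC_p$ admits a $\Gamma$-equivariant refinement.
\end{propn}
\begin{proof}
  Let $g\colon\Latt\to\Sm$ send $M$ to $\Z[M]$. The maps $M\to\Z[M]^\times$ induce an equivariant map $E\to P\circ g$, and we claim that it exhibits $P$ as the left Kan extension of $E$. The relevant comma category at $A$ is $\Latt_{/A^\times}$, which has finite coproducts and so is sifted. The colimit of $M$ over it, formed in connective $\Z$-modules, is $A^\times$. The claim follows because $\Sph_p[B(-)]$ preserves sifted colimits.

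  We therefore have equivariant maps
  \[ \Nat(E,T)\longrightarrow\Nat(E,\TC_p\circ g)\simeq\Nat(P,\TC_p), \]
  the first induced by $\Sph[M]\to\Z[M]$. By naturality, $\mathrm{tr}\circ v$ is the image of the composite $E(M)\to K_p(\Sph[M])\to T(M)$. This point lifts to a homotopy fixed point by Theorem~\ref{thm:rigid}.
\end{proof}

\subsection{From units to K-theory}
We identify Zariski sheaves on $\Sm^\op$ with Zariski sheaves on all smooth schemes of finite type over $\Z$, and write $F^0(X)=\pi_0F(X)$. The Picard stack $\Pic$ is the sheafification of $B\cO^\times$. A sheaf of modules $F$ over $\Sigma^\infty_+\Pic$ satisfies the \emph{projective bundle formula} if for all $X$ and $n$ the map
\[ (1,x,\dots,x^n)\colon\bigoplus_{i=0}^nF(X)\longrightarrow F(\PP^n_X),\qquad x=[\cO(1)]-1, \]
is an equivalence. Note that $x^{n+1}=0$, since $\PP^n$ is covered by $n+1$ open subsets on which $x$ vanishes. We use the universal property of K-theory in the following form.

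\begin{thm}[Annala--Iwasa \cite{AI}]\label{thm:AI}
  In the $\infty$-category of $\Sigma^\infty_+\Pic$-modules in Zariski sheaves of spectra on smooth $\Z$-schemes, the map $\Sigma^\infty_+\Pic\to K$ is the universal map to a module satisfying the projective bundle formula.\qed
\end{thm}

\begin{observation}\label{obs:initial}
  The modules satisfying the projective bundle formula are closed under limits, shifts and $F\mapsto F(X\times-)$, hence under internal homs from arbitrary modules. The localization onto them is therefore symmetric monoidal \cite[2.2.1.9]{HA}. So $K$ is the initial commutative $\Sigma^\infty_+\Pic$-algebra satisfying the formula.

  Let $\mathcal A\subseteq\Fun(\Sm,\CAlg(\Sp_p))_{P/}$ be the full subcategory of maps $P\to F$ for which $F$ is a Zariski sheaf satisfying the projective bundle formula. For a $p$-complete sheaf $F$, maps from $P$ are the same as maps from $\Sigma^\infty_+\Pic$. Thus $v\colon P\to K_p$ is an initial object of $\mathcal A$. The map $\mathrm{tr}\circ v\colon P\to\TC_p$ also lies in $\mathcal A$, because $\TC_p$ is a localizing invariant and the trace is multiplicative.
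\end{observation}

\begin{lemma}\label{lemma:twist}
  If $f\colon P\to F$ lies in $\mathcal A$, then so does $f\circ\psi^a$ for every $a\in\Gamma$.
\end{lemma}
\begin{proof}
  Since $F$ is a sheaf, $f$ induces natural homomorphisms
  \[ H^1_{\mathrm{Zar}}(X;\cO^\times\otimes\Z_p)\longrightarrow F^0(X)^\times. \]
  For a line bundle $L$ and $b\in\Z_p$, let $L^b$ denote the image of $L\otimes b$. The class of $L$ with respect to $f\circ\psi^a$ is then $L^a$.

  Put $\Lambda=F^0(\mathrm{Spec}\,\Z)$. In $F^0(\PP^1)=\Lambda[x]/x^2$ we have $\cO(1)^b=1+c(b)x$; the constant term is found by restricting to a point. The function $c\colon\Z_p\to\Lambda$ is additive, and $c(1)=1$. Write $a=k+pb$ with $k$ an integer prime to $p$. Then $c(a)=k+pc(b)$, which is a unit because $F$ is $p$-complete.

  Restriction to a line shows that the class $y=\cO(1)^a-1$ in $F^0(\PP^n)=\Lambda[x]/x^{n+1}$ is congruent to $c(a)x$ modulo $x^2$. Thus $1,y,\dots,y^n$ is obtained from $1,x,\dots,x^n$ by an invertible triangular matrix over $\Lambda$. This proves the formula for $f\circ\psi^a$ and all $X$.
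\end{proof}

\begin{thm}\label{thm:action}
  The functor $K_p$ from connective $\mathbb E_\infty$-rings to $\CAlg(\Sp_p)$ admits a $\Gamma$-action for which $\mathrm{tr}\colon K_p\to\TC_p$ and $v\colon P\to K_p|_{\Sm}$ refine to equivariant maps.
\end{thm}
\begin{proof}
  We start with smooth algebras. By Lemma~\ref{lemma:twist}, the action of $\Gamma$ on $P$ induces an action on the $\infty$-category $\mathcal A$. An object of $\mathcal A^{h\Gamma}$ consists of a functor $F$ with $\Gamma$-action and an equivariant map $P\to F$ whose underlying map lies in $\mathcal A$. Since $\mathcal A$ has an initial object, so does $\mathcal A^{h\Gamma}$, and the forgetful functor preserves it. This gives an action on $K_p|_{\Sm}$ making $v$ equivariant. By Proposition~\ref{propn:units}, $\TC_p|_{\Sm}$ with its given action also defines an object of $\mathcal A^{h\Gamma}$. We obtain an equivariant map $K_p|_{\Sm}\to\TC_p|_{\Sm}$. Its underlying map is the unique map under $P$, which is the trace.

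  Next, connective K-theory of commutative rings is left Kan extended from $\Sm$ \cite[Appendix~A]{EHKSY}. The categories $\Sm_{/A}$ are sifted, so the same holds for $K_p$ as a functor to $\CAlg(\Sp_p)$. The action and the equivariant structure on the trace therefore extend to all commutative rings.

  Finally, for a connective $\mathbb E_\infty$-ring $R$ the natural square of $\mathbb E_\infty$-rings
  \begin{equation}\label{eq:DGM}
    \begin{tikzcd}
      K_p(R)\ar[r]\ar[d] & \TC_p(R)\ar[d]\\
      K_p(\pi_0R)\ar[r] & \TC_p(\pi_0R)
    \end{tikzcd}
  \end{equation}
  is a pullback \cite[7.0.0.2]{DGM}. The right-hand map is equivariant by naturality, and we have just made the bottom map equivariant. We give $K_p(R)$ the action on the pullback. For discrete $R$ this is the action already constructed.
\end{proof}

\subsection{Comparison with Quillen's operations}\label{subsec:quillen}
Quillen's $k$-th operation can be realized as a natural self-map $\Psi^k$ of the functor $\Omega^\infty K$ on commutative rings. One may use \cite{Riou} together with left Kan extension from $\Sm$, or the polynomial functoriality of K-theory \cite{BGMN}. We only need that $\Psi^k$ is natural and induces the classical operation on $K_0$.

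Over $\Z[1/N]$, consider the pointed schemes $Y_m=\{-m,\dots,m\}\times\mathrm{Gr}(m,2m)$. By \cite[4.3.13]{MV}, the tautological classes $u_m\in K_0(Y_m)$ define an equivalence of pointed motivic spaces
\begin{equation}\label{eq:MV}
  \colim_mY_m\simeq\Omega^\infty K.
\end{equation}
The spectrum $K(Y_m)$ is a finite sum of copies of $K(\Z[1/N])$, and the restrictions $K(Y_{m+1})\to K(Y_m)$ are split surjective.

\begin{lemma}\label{lemma:splitting}
  Let $\theta$ be a natural self-map of the spectrum $K_p(A)$, for commutative $\Z[1/N]$-algebras $A$. Suppose that $\theta[L]=[L]^k$ for all line bundles over smooth algebras. If $\kappa\colon\Omega^\infty K\to\Omega^\infty K_p$ denotes completion, then $\Omega^\infty\theta\circ\kappa$ and $\kappa\circ\Psi^k$ are naturally homotopic.
\end{lemma}
\begin{proof}
  As $\Omega^\infty K$ is left Kan extended from smooth algebras, it suffices to find a homotopy there. On smooth schemes, $\Omega^\infty K$ and $\Omega^\infty K_p$ are $\mathbb A^1$-invariant Nisnevich sheaves. By \eqref{eq:MV} and the Milnor sequence,
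  \[ \pi_0\Map(\Omega^\infty K,\Omega^\infty K_p)\cong\lim_mK_p^0(Y_m). \]
  So we must show that $\theta(u_m)=\Psi^k(u_m)$ in $K_p^0(Y_m)$. This can be checked after pulling back to the flag bundle, and then to an affine Jouanolou torsor over it. There $u_m$ is an integral combination of line bundles on each component. Both operations are additive on $\pi_0$ and agree on line bundles.
\end{proof}

\begin{thm}\label{thm:quillen}
  For every integer $k$ prime to $p$, there is a homotopy $\Omega^\infty\psi^k\circ\kappa\simeq\kappa\circ\Psi^k$ that is natural in commutative rings.
\end{thm}
\begin{proof}
  On $P$ the operation $\psi^k$ is induced by the $k$-th power map of $\cO^\times$. Since $v$ is equivariant and $K_p$ is a sheaf on $\Sm^\op$, we get $\psi^k[L]=[L]^k$. Now apply Lemma~\ref{lemma:splitting} with $N=1$.
\end{proof}

\section{Continuity}\label{sec:cont}
So far $\Gamma$ has been a discrete group. Call a $\Gamma$-module \emph{smooth} if each element is killed by a power of $p$ and has open stabilizer. Call a spectrum with $\Gamma$-action smooth if all its homotopy groups are. We use the closure properties from Lemma~\ref{lemma:smooth} throughout. In this section we prove:

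\begin{thm}\label{thm:continuity}
  For every connective $\mathbb E_\infty$-ring $R$ and every $m\geq1$, the spectra $K_p(R)/p^m$ and $\TC_p(R)/p^m$ are smooth.
\end{thm}

This implies part (3) of Theorem~\ref{introthm:main}, since $\pi_n(Y)/p^m$ embeds into $\pi_n(Y/p^m)$ for every spectrum $Y$.

\subsection{Topological cyclic homology}
\begin{propn}\label{propn:TCsmooth}
  For connective $R$, the spectrum $\TC_p(R)/p$ is smooth.
\end{propn}
\begin{proof}
  We use the notation of Construction~\ref{constr:TC}. For a bounded below spectrum $Z$, the local system $X_R\otimes Z$ inherits a Frobenius. Let $\TC(R;Z)$ be the $p$-completed fiber of
  \[ \can-\varphi\colon r_*(X_R\otimes Z)\longrightarrow r_*q_\dagger(X_R\otimes Z). \]
  This is an exact functor of $Z$ with values in spectra with $\Gamma$-action, and $\TC(R;\Sph/p)=\TC_p(R)/p$. As in Proposition~\ref{propn:TC}, its underlying spectrum is $\TC_p$ of the cyclotomic spectrum $\THH(R)\otimes Z$. It is therefore $(d-2)$-connective when $Z$ is $d$-connective \cite[\S2]{CMM}. The Postnikov tower of $\Sph/p$ now reduces us to the case $Z=\F_p$.

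  Put $Y=X_R\otimes\F_p$. We first note that $s^*Y=R^{\otimes B\Z_p}\otimes\F_p$ is smooth. This functor of $R$ preserves sifted colimits, so we may assume $R=\Sym(V)$ with $V$ a finite sum of copies of $\Sph$. Then $s^*Y$ is equivariantly the sum of the spectra $\Sym^n(V\otimes B\Z_{p+})\otimes\F_p$, which have finite homotopy groups.

  Next, $\pi_*r_*\F_p=\F_p[t]$ with $|t|=-2$, and the open subgroup $1+p\Z_p$ fixes $t$. We restrict to this subgroup for the rest of the proof. Let $Q=\pi_*r_*Y$. By Lemma~\ref{lemma:padic}, $r_*Y$ is the $\T$-homotopy fixed point spectrum of an $\F_p$-module. Hence the equivariant map $r_*Y\otimes_{r_*\F_p}\F_p\to s^*Y$ is an equivalence, and by \cite[II.4.2]{NS} the map $\can$ induces the localization $Q\to Q[t^{-1}]$ on homotopy groups. The first fact shows that, up to shifts, $Q/tQ$ and the kernel of $t$ on $Q$ are subquotients of $\pi_*s^*Y$. They are thus smooth. It follows that the $t$-power torsion in $Q$ is smooth, and so is $Q[t^{-1}]/\can(tQ)$.

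  The Frobenius of $Y$ is $\F_p$-linear. For $z\in Q$ we therefore have
  \[ \varphi(tz)=q^*(t)\,\varphi(z)=pt\,\varphi(z)=0. \]
  So $\can-\varphi$ agrees with $\can$ on $tQ$. Its cokernel is thus a quotient of $Q[t^{-1}]/\can(tQ)$. Its kernel is an extension of a submodule of $Q/tQ$ by a submodule of the $t$-power torsion. Both are smooth, and hence so is $\TC(R;\F_p)$.
\end{proof}

\subsection{Algebraic K-theory}
\begin{propn}\label{propn:Ksmooth}
  For a commutative ring $A$, the spectrum $K_p(A)/p$ is smooth.
\end{propn}
\begin{proof}
  The action is left Kan extended from $\Sm$, so we may assume $A\in\Sm$.

  Let $z\in\pi_n(K(A)/p)$ with $n\geq2$. It is represented by a map of pointed motivic spaces
  \[ \mathrm{Spec}(A)_+\wedge(S^{n-1}\cup_pe^n)\longrightarrow\Omega^\infty K. \]
  The source is compact, so by \eqref{eq:MV} this factors through a pointed map $f$ to some $Y_m$. Then $z$ lies in the image of the equivariant homomorphism
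  \[ f^*\colon\widetilde K_p^0(Y_m)\longrightarrow\pi_n(K_p(A)/p). \]
  Its source is a finitely generated $\Z_p$-module and its target is killed by $p^2$. The image is therefore a finite $\Gamma$-submodule, and hence smooth.

  For $n=0,1$ we raise the degree. Let $\{w\}\in\pi_1K_p(\Z[w^{\pm1}])$ be the class of the unit $w$. It is the image of $1$ under an equivariant homomorphism from $\pi_1B\Z_p=\Z_p$, because $v$ is equivariant. Multiplication by $\{w\}$ gives a map
  \[ \pi_n(K_p(A)/p)\longrightarrow\pi_{n+1}(K_p(A[w^{\pm1}])/p), \]
  which thus commutes with $1+p^2\Z_p$. It is injective by the fundamental theorem of K-theory. Applying it twice reduces us to the previous case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:continuity}]
  By induction on $m$ it suffices to treat $m=1$. For $\TC_p$ this is Proposition~\ref{propn:TCsmooth}. For $K_p$ it follows from Propositions~\ref{propn:TCsmooth} and~\ref{propn:Ksmooth} and the equivariant pullback \eqref{eq:DGM}.
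\end{proof}

\begin{warning}
  If $\pi_nK_p(R)$ is a finitely generated $\Z_p$-module, then the theorem shows that $\Gamma\to\mathrm{End}(\pi_nK_p(R))$ is continuous for the $p$-adic topology. In general, continuity has to be understood one element at a time. Indeed, let $\mathrm{Spec}\,A_n$ be a Jouanolou torsor over $\PP^n$, so that $K_0(A_n)=\Z[x]/x^{n+1}$. For $n\geq p^m$, the classical operation $\psi^{1+p^m}$ moves the class $1+x$ modulo $p$. Hence no open subgroup of $\Gamma$ acts trivially on $K_0(\prod_nA_n)/p$, for any action that extends Quillen's operations.
\end{warning}

\section{Operations from multiplicative norms}\label{sec:norm}
In this final section $R$ need not be connective. We use the following result of \cite[Corollary~C and the subsequent discussion]{CHLL}, which builds on \cite{EH,BGMN}. For a finite group $G$, there is a functor that assigns to a symmetric monoidal stable $\infty$-category $\mathcal C$ a normed $G$-spectrum with $H$-fixed points $K(\Fun(BH,\mathcal C))$. Its transfers and norms are induced by induction and tensor induction.

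\begin{propn}\label{propn:norm}
  Let $\ell\neq p$ be a prime with $\ell\not\equiv1\bmod p$. For $\mathbb E_\infty$-rings $R$ in which $\ell$ is invertible, there is a natural self-map $\psi_N^\ell$ of the spectrum $K_p(R)$ such that
  \[ \psi_N^\ell[V]=\frac{\ell\,[(V^{\otimes\ell})_{hC_\ell}]-[V]^\ell}{\ell-1} \]
  for every perfect $R$-module $V$. On discrete rings there is a natural homotopy $\Omega^\infty\psi^\ell_N\circ\kappa\simeq\kappa\circ\Psi^\ell$.
\end{propn}
\begin{proof}
  Let $G=C_\ell$, and let $X$ be the normed $G$-spectrum associated to the perfect $R$-modules. Apply geometric fixed points to its norm multiplication $N_e^GK(R)\to X$, and use the diagonal equivalence $K(R)\simeq\Phi^GN_e^GK(R)$ \cite{HHR}. This gives a natural map of spectra $\nu\colon K(R)\to\Phi^GX$, which sends $[V]$ to the image of $[V^{\otimes\ell}]\in\pi_0X^G$.

  Since $\ell\neq p$, the map $X^G\to X^{hG}$ splits the cofiber sequence $X_{hG}\to X^G\to\Phi^GX$ after $p$-completion. Let $\rho\colon(\Phi^GX)^\wedge_p\to(X^G)^\wedge_p$ be the resulting natural section. As $\ell$ is invertible in $R$, the homotopy orbits of a perfect module with $G$-action are perfect. Homotopy orbits and restriction thus induce maps $\mathrm{orb},\mathrm{res}\colon X^G\to K(R)$, and we put
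  \[ \chi=\frac{\ell\cdot\mathrm{orb}-\mathrm{res}}{\ell-1}\colon(X^G)^\wedge_p\to K_p(R),\qquad\psi_N^\ell=\chi\circ\rho\circ\nu. \]
  The difference $\rho\nu[V]-[V^{\otimes\ell}]$ is a transfer, and $\chi$ vanishes on transfers. This proves the formula.

  For a line bundle $L$ over a discrete ring, $G$ acts trivially on $L^{\otimes\ell}$. So $\psi^\ell_N[L]=[L]^\ell$, and the last statement follows from Lemma~\ref{lemma:splitting} with $N=\ell$.
\end{proof}

For connective $R$ in which $\ell$ is invertible, both $\psi^\ell_N$ and $\psi^\ell$ are defined. We have not shown that they agree as maps of spectra.

\appendix
\section{Smooth modules}
Here we prove the closure properties used in Section~\ref{sec:cont}. The point that needs an argument is that smoothness passes to extensions, although these are formed in modules over the discrete group.

\begin{lemma}\label{lemma:smooth}
  Let $\Gamma'$ be an open subgroup of $\Gamma$. Every $\Gamma'$-module that is a finite $p$-group is smooth. Smooth $\Gamma'$-modules are closed under submodules, quotients, direct sums and extensions. Consequently, smooth spectra are closed under colimits and finite limits.
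\end{lemma}
\begin{proof}
  Subgroups of finite index in $\Gamma'$ are open, which proves the first claim. Closure under submodules, quotients and sums is clear.

  Let $0\to N'\to N\to N''\to0$ be exact with $N'$ and $N''$ smooth, and let $z\in N$. Then $p^mz=0$ for some $m$. Choose an open subgroup $U\cong\Z_p$ fixing the image of $z$ in $N''$, and a topological generator $\gamma$ of $U$. Choose an open subgroup $U'\subseteq U$ fixing $(\gamma-1)z\in N'$. For $u\in U'$ we have
  \[ (\gamma-1)(u-1)z=(u-1)(\gamma-1)z=0. \]
  The stabilizer of $(u-1)z\in N'$ is open and contains $\gamma$, so it contains $U$. It follows that $u\mapsto(u-1)z$ is a homomorphism on $U'$. Its values are killed by $p^m$, so it vanishes on the open subgroup $(U')^{p^m}$. Thus $z$ has open stabilizer.

  The statement about spectra follows from the long exact sequence of a cofiber sequence, as all colimits are built from cofibers and direct sums.
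\end{proof}

\end{document}
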